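# Nested theta sums of higher depth and the colored Jones polynomials of graph knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the colored Jones polynomial is a complete invariant of graph knots, the knots of simplicial volume zero. In particular, Vassiliev invariants separate these knots. More strongly, the colored Jones functions of all graph knots are linearly independent over $\mathbb Q(q,q^n)$. The proof writes them as nested truncated theta sums and recovers the knot by means of derivations which lower the depth of nesting. We also show that no finite part of the Melvin–Morton–Rozansky expansion suffices.

## 1. Introduction and statement of results

This paper concerns the colored Jones polynomials of *graph knots*, the knots in $S^3$ whose exterior has simplicial volume zero. We express these polynomials as nested theta sums and recover the knot from the way in which the sums are nested.

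A basic problem in knot theory asks whether Vassiliev invariants separate knots (see [19, Section 2]). The best studied family of such invariants comes from the colored Jones polynomial. This family cannot separate all knots, since it agrees on mutants [17] and on certain other pairs [25]. It is therefore natural to ask on which geometric classes of knots it is complete. The volume conjecture [18] singles out the graph knots: it predicts that the colored Jones polynomial recognizes this class, but says nothing about telling its members apart. We settle that question.

For $n\in\frac12\mathbb N_0$, let $J_K(n)\in\mathbb Z[q^{\pm1/2}]$ be the Jones polynomial of the zero-framed knot $K$, colored by the irreducible representation of $\mathfrak{sl}_2$ of dimension $2n+1$. We normalize it so that the unknot has the value
$$u(n):=\frac{q^{n+\frac12}-q^{-n-\frac12}}{q^{\frac12}-q^{-\frac12}}.$$

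The classical case is that of a torus knot $T_{r,s}$, for which [16]
$$q^{rsn(n+1)}J_{T_{r,s}}(n)=\sum_{\nu=-n}^{n}q^{r\nu(s\nu+1)}u(s\nu).$$
This is a truncated unary theta series. Under $n\mapsto n-1$ it changes by a much simpler function, namely $q^{rsn^2}$ times a Laurent polynomial in $q^n$, and one can read off the knot from this difference.

For a general graph knot the corresponding difference is again a sum, but one of smaller depth. Following this descent to its end gives our main result.

**Theorem 1.1.** *If $K$ and $K'$ are graph knots and $J_K(n)=J_{K'}(n)$ for infinitely many $n$, then $K$ and $K'$ are isotopic. In particular, rational Vassiliev invariants separate graph knots.*

In fact there are no linear relations at all.

**Theorem 1.2.** *Let $K_1,\dots,K_m$ be distinct graph knots and let $Q_1,\dots,Q_m$ be polynomials in two variables over $\mathbb Q$. If*
$$\sum_{j=1}^m Q_j(q,q^n)J_{K_j}(n)=0$$
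*for infinitely many $n$, then every $Q_j$ is zero. Moreover, the functions $J_K/u$, with $K$ a prime graph knot, are algebraically independent over $\mathbb Q(q,q^n)$.*

The closest earlier results use either the degree of $J_K(n)$ or the Alexander polynomial $\Delta_K$, which $J_K$ determines [3]. H. Murakami and J. Murakami [18] observed that $\Delta_K$ recognizes the unknot among graph knots. The strong slope conjecture holds for graph knots by work of Baker, Motegi, and Takata [2], and Kalfagianni [12] showed that this conjecture implies the detection of torus knots. It is classical that $\Delta_K$ distinguishes algebraic knots from one another [7]. On the other hand, writing $L_{r,s}$ for the $(r,s)$-cable of $L$, the graph knots
$$(T_{3,2})_{13,2}\,\#\,T_{15,2}\qquad\text{and}\qquad (T_{3,2})_{15,2}\,\#\,T_{13,2}\tag{1.1}$$
have the same Alexander polynomial and the same signature function (see [11]). As far as we know, Theorem 1.1 was open beyond special cases of the kind just listed.

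The Alexander polynomial is the first term of an infinite expansion. Put $q=e^h$ and $x=(n+\frac12)h$. The Melvin–Morton–Rozansky theorem [3, 15, 21] states that
$$\frac{J_K(n)}{u(n)}=\Lambda_K(x,h)\in\mathbb Q[[x,h]],\qquad \Lambda_K(x,0)=\frac1{\Delta_K(e^{2x})},\tag{1.2}$$
where $\Delta_K$ is symmetric and $\Delta_K(1)=1$. Our last result shows that Theorem 1.1 cannot be obtained from any fixed number of terms of this expansion.

**Theorem 1.3.** *For every $m\in\mathbb N_0$ there are distinct prime graph knots $K$ and $K'$ with $\Lambda_K\equiv\Lambda_{K'}\pmod{h^{m+1}}$.*

We use several known techniques. Proving that sums are independent by showing that their summands do not telescope goes back to Karr [13] and Schneider [22], and the argument with orbits of poles in Section 4 goes back to Abramov [1]. Our recursive definition of depth has the same form as the one for quantum modular forms in [6], with a shift in place of the modular group. The derivations in Section 3 are a discrete version of the familiar operation of removing one form from an iterated integral [8]. The use of a lexicographically largest word in Section 5 is modeled on the theory of shuffle algebras [20].

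Section 2 collects facts about graph knots and their colored Jones polynomials. In Section 3 we define depth and construct the derivations. Section 4 proves the independence of the theta terms which occur as summands. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6. Section 7 lists some questions that remain.

## 2. Preliminaries

### 2.1. Graph knots and forests

For coprime integers $r$ and $s\ge2$, the cable $L_{r,s}$ winds $r$ times along the meridian and $s$ times along the preferred longitude of $L$. By [24] and [10, Corollary 4.2], the graph knots are exactly the knots obtained from the unknot by cablings and connected sums. By induction they are invertible, so the orientations of the knots play no role.

We record these constructions recursively. A *forest* is a finite, possibly empty, multiset of trees. A *tree* is a triple $\tau=(r,s,\Phi)$ in which $\Phi$ is a forest, $s\ge2$, $\gcd(r,s)=1$, and
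$$|r|>s\quad\text{if }\Phi\text{ is empty}.$$
We picture $\tau$ as a root vertex carrying $(r,s)$, whose children are the roots of the trees in $\Phi$. We write $|\tau|$ and $|\Phi|$ for the numbers of vertices.

The knot of a forest is the connected sum of the knots of its trees, the empty forest giving the unknot. The knot of $(r,s,\Phi)$ is the $(r,s)$-cable of the knot of $\Phi$. Every graph knot arises from a forest, because $T_{\pm1,s}$ is trivial and every nontrivial torus knot can be written as $T_{r,s}$ with $|r|>s\ge2$. We do not need to know that the forest is unique; this follows from Theorem 5.3.

### 2.2. The colored Jones polynomial

Extend $J_K$ by $J_K(-1-n):=-J_K(n)$. We use the formula
$$u(n)J_{K\#K'}(n)=J_K(n)J_{K'}(n)\tag{2.1}$$
and the cabling formula [16, 26]
$$J_{L_{r,s}}(n)=q^{-rsn(n+1)}\sum_{\nu=-n}^{n}q^{r\nu(s\nu+1)}J_L(s\nu),\tag{2.2}$$
where $\nu$ increases in steps of one. We fix the choice between $q$ and $q^{-1}$ so that (2.2) holds.

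Put $q=e^h$. For fixed $n$, the coefficient of $h^j$ in $J_K(n)$ is a Vassiliev invariant of order at most $j$ [4, 5]. For fixed $K$, it is an odd polynomial in $n+\frac12$ with rational coefficients [15]. We may therefore regard $J_K$ as an element of $\mathbb Q[n][[h]]$, with $n$ an indeterminate. Two elements of this ring which agree at infinitely many values of $n$ are equal.

Write $J_\tau$ and $J_\Phi$ for the colored Jones functions of the knots of a tree and of a forest. For $\tau=(r,s,\Phi)$, set
$$A_\tau(n):=q^{rsn(n+1)}J_\tau(n).$$
If $\Phi$ consists of the $k$ trees $\tau_j=(r_j,s_j,\Phi_j)$, set
$$B_\Phi:=\prod_{j=1}^kA_{\tau_j},\qquad \kappa(\Phi):=\sum_{j=1}^kr_js_j.$$
Then (2.1) gives
$$J_\Phi(n)=q^{-\kappa(\Phi)n(n+1)}u(n)^{1-k}B_\Phi(n),\tag{2.3}$$
which also holds for $k=0$. Isolating the terms $\nu=\pm n$ in (2.2), we find
$$A_\tau(n)-A_\tau(n-1)=q^{rsn^2}\big(q^{rn}J_\Phi(sn)-q^{-rn}J_\Phi(sn-1)\big).\tag{2.4}$$

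Let $\rho:=r-s\kappa(\Phi)$, so that $\gcd(\rho,s)=1$. Substituting (2.3) into (2.4) yields
$$A_\tau(n)-A_\tau(n-1)=\varphi^+(n)B_\Phi(sn)-\varphi^-(n)B_\Phi(sn-1),\tag{2.5}$$
where
$$\varphi^+(n):=q^{\rho sn^2+\rho n}u(sn)^{1-k},\qquad \varphi^-(n):=q^{\rho sn^2-\rho n}u(sn-1)^{1-k}.\tag{2.6}$$
These two functions depend only on $(s,\rho,k)$.

### 2.3. A difference field

We work in the field $\Omega:=\mathbb Q(n)((h))$, on which we define
$$\sigma z(n):=z(n-1),\qquad \nabla z:=z-\sigma z.$$
A periodic rational function is constant, so the kernel of $\nabla$ is $C:=\mathbb Q((h))$. Note that $q^\beta\in C$ for every $\beta\in\mathbb Q$, and that $q^\beta$ is a root of unity only if $\beta=0$. The product rule is
$$\nabla(yz)=y\nabla z+z\nabla y-(\nabla y)(\nabla z).\tag{2.7}$$

Put
$$X:=q^n,\qquad G:=q^{n^2},\qquad F:=C(X),\qquad E:=C(X,G).$$
Since $\sigma X=q^{-1}X$ and $\sigma G=qX^{-2}G$, the fields $F$ and $E$ are stable under $\sigma$.

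**Lemma 2.1.** *The elements $X$ and $G$ are algebraically independent over $C$. If a finite sum $\sum_{c\in\mathbb Z} f_cG^c$ with $f_c\in F$ lies in $\nabla E$, then $f_cG^c\in\nabla(FG^c)$ for every $c$.*

*Proof.* The powers of $X$ are eigenvectors of the $C$-linear map $\sigma$ with distinct eigenvalues. Hence $X$ is transcendental over $C$.

Suppose that $G$ is algebraic over $F$, with monic minimal polynomial of degree $d$ and constant term $f\ne0$. Applying $\sigma$ and using the uniqueness of the minimal polynomial gives $\sigma f=(qX^{-2})^df$. This is impossible, because $\sigma$ preserves the degree in $X$.

We may now embed $E$ in the field of formal Laurent series $F((G))$. The map $\sigma$ extends termwise and preserves each $FG^c$. Comparing coefficients of $G^c$ proves the second claim. $\square$

## 3. Nested sums of higher depth

### 3.1. The depth filtration

**Definition.** Let $R_{-1}:=\{0\}$. For $d\ge0$, let
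$$P_d:=\{z\in\Omega:\nabla z\in R_{d-1}\},$$
and let $R_d$ be the $E$-linear span of $P_d$. The elements of $R_d\setminus R_{d-1}$ are said to have *depth* $d$.

Thus $P_0=C$ and $R_0=E$.

**Lemma 3.1.** *The following hold for $d,e\ge0$.*

1. *The space $R_d$ is stable under $\sigma$, and $R_{d-1}\subset P_d\subset R_d$.*
2. *We have $P_dP_e\subset P_{d+e}$ and $R_dR_e\subset R_{d+e}$.*
3. *With $V_d:=P_d/R_{d-1}$, multiplication gives an isomorphism $E\otimes_CV_d\to R_d/R_{d-1}$.*

*Proof.* (1) We use induction on $d$. Since $R_{d-1}$ is stable under $\sigma$, it lies in $P_d$. For $z\in P_d$ we then have $\sigma z=z-\nabla z\in P_d$. Hence $R_d$ is stable.

(2) We use induction on $d+e$. If $y\in P_d$ and $z\in P_e$, then every term on the right of (2.7) lies in $R_{d+e-1}$. This proves the first inclusion, which implies the second.

(3) Surjectivity is clear. If injectivity fails, choose a shortest relation
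$$v_1+e_2v_2+\dots+e_mv_m=0\quad\text{in }R_d/R_{d-1},$$
with $e_j\in E$ and with $v_1,\dots,v_m\in V_d$ linearly independent over $C$. The map $\sigma$ acts on the quotient and fixes each $v_j$. Applying $\nabla$ gives the shorter relation $\sum_{j\ge2}(\nabla e_j)v_j=0$. Thus every $e_j$ lies in $C$, a contradiction. $\square$

By part (2), $V:=\bigoplus_{d\ge0}V_d$ is a commutative $C$-algebra, graded by $d$, with $V_0=C$. We write $[z]$ for the class in $V_d$ of $z\in P_d$.

### 3.2. Derivations which lower the depth

**Lemma 3.2.** *Let $\lambda:E\to C$ be a $C$-linear map which vanishes on $\nabla E$. There is a $C$-linear derivation $D_\lambda$ of $V$, of degree $-1$, with the following property. If $d\ge1$, $z\in P_d$, and*
$$\nabla z\equiv\sum_je_jz_j\pmod{R_{d-2}}\qquad(e_j\in E,\ z_j\in P_{d-1}),$$
*then $D_\lambda[z]=\sum_j\lambda(e_j)[z_j]$.*

*Proof.* By Lemma 3.1 (3), the formula defines a $C$-linear map $P_d\to V_{d-1}$. If $z=ez'$ with $e\in E$ and $z'\in P_{d-1}$, then (2.7) gives
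$$\nabla z\equiv(\nabla e)z'\pmod{R_{d-2}}.$$
As $\lambda(\nabla e)=0$, the map vanishes on $R_{d-1}$ and descends to $V_d$. We let $D_\lambda$ be zero on $V_0$.

For $y\in P_d$ and $z\in P_e$ with $d,e\ge1$, the last term of (2.7) lies in $R_{d+e-2}$. The other two terms give the Leibniz rule. $\square$

## 4. Independence of the theta terms

A *label* is a quadruple of integers $\ell=(a,s,\rho,k)$ with $a\ge1$, $s\ge2$, $k\ge0$, and $\gcd(\rho,s)=1$, such that $|\rho|>s$ if $k=0$. We attach to it the numbers
$$N:=sa,\qquad c:=\rho sa^2\neq0,$$
and, with $\varphi^\pm$ as in (2.6), the *theta term*
$$f_\ell(n):=\sum_{i=0}^{a-1}\big(\varphi^+(an-i)-\varphi^-(an-i)\big)\in FG^c.$$
Since $c/N^2=\rho/s$ is in lowest terms on the right, *the triple $(c,N,k)$ determines the label*.

**Proposition 4.1.** *The classes of the functions $f_\ell$ in $E/\nabla E$ are linearly independent over $C$.*

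*Proof.* Suppose that a nontrivial linear combination lies in $\nabla E$. By Lemma 2.1, we may assume that all labels which occur in it have the same value of $c$.

We first normalize the terms. For a label $\ell$, put
$$g_\ell(n):=q^{cn^2}\big(q^{Nn}-q^{-Nn}\big)^{1-k}.$$
Completing the square shows that
$$\varphi^\pm(an-i)=\eta\, g_\ell(n-\beta),\qquad \beta=\frac ia\mp\frac1{2N},$$
where $\eta=q^{-\rho/(4s)}(q^{1/2}-q^{-1/2})^{k-1}\in C^\times$. Because $s\ge2$, these $2a$ values of $\beta$ are distinct modulo $1$.

Changing $\beta$ by an integer does not change the class of $g_\ell(n-\beta)$ modulo $\nabla E$. Let $\widetilde f_\ell$ be obtained from $f_\ell/\eta$ by moving each $\beta$ into $[0,1)$. By Lemma 2.1, our relation takes the form
$$\sum_\ell t_\ell\widetilde f_\ell=\nabla(yG^c)=G^c\big(y(X)-q^cX^{-2c}y(X/q)\big),\tag{4.1}$$
where $y\in F$, the sum is finite and nonempty, and every $t_\ell$ lies in $C^\times$.

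*Step 1: $y$ is a Laurent polynomial.* Divide (4.1) by $G^c$ and consider poles in $X$ at nonzero points of an algebraic closure of $C$. If $k\le1$, then $G^{-c}g_\ell(n-\beta)$ has no such pole. If $k\ge2$, then its poles are the points
$$X=\zeta q^\beta,\qquad \zeta^{2N}=1,$$
and each has order exactly $k-1$. Two points $\zeta q^\beta$ and $\zeta'q^{\beta'}$ of this kind lie in the same orbit of $q^{\mathbb Z}$ only if $\zeta=\zeta'$ and $\beta\equiv\beta'\pmod1$. Since every $\beta$ lies in $[0,1)$, the left-hand side has at most one pole in each orbit.

Suppose that $y$ has a pole in an orbit $\xi q^{\mathbb Z}$. Let $j_0$ and $j_1$ be the least and greatest $j$ for which $\xi q^j$ is a pole of $y$. Then the right-hand side has poles at both $\xi q^{j_0}$ and $\xi q^{j_1+1}$, which is impossible. Hence $y\in C[X^{\pm1}]$, and neither side has a pole at a nonzero point.

*Step 2: no label with $k\ge2$ occurs.* Otherwise choose a label $\ell$ in (4.1) with $k$ maximal and, subject to this, with $N$ maximal. It is unique. Let $\zeta$ be a primitive $2N$-th root of unity, and consider the point $X=\zeta q^{1/(2N)}$.

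Exactly one term of $\widetilde f_\ell$ has a pole there, and its order is $k-1$. Any other label with the same $k$ has $N'<N$, so $\zeta^{2N'}\ne1$ and it contributes no pole there. Labels with smaller $k$ contribute poles of smaller order. The pole therefore survives in the sum, contrary to Step 1.

*Step 3: no label with $k\le1$ occurs.* The space $G^cC[X^{\pm1}]$ has the basis
$$e_\beta:=q^{c(n-\beta)^2}\qquad\Big(\beta\in\tfrac1{2c}\mathbb Z\Big),$$
and $\sigma e_\beta=e_{\beta+1}$. Let $\mu$ be the $C$-linear map which sends $e_\beta$ to the point mass $\delta(\beta)$ on $\mathbb Q/\mathbb Z$. It annihilates the right-hand side of (4.1), so
$$\sum_\ell t_\ell\,\mu(\widetilde f_\ell)=0.\tag{4.2}$$

If $k=1$, then $g_\ell=e_0$, and
$$\mu(\widetilde f_\ell)=\sum_{i\bmod a}\ \sum_{\varepsilon=\pm1}\varepsilon\,\delta\Big(\frac1a\Big(i-\frac\varepsilon{2s}\Big)\Big).\tag{4.3}$$
If $k=0$, then $g_\ell=q^{-N^2/(4c)}\big(e_{-1/(2\rho a)}-e_{1/(2\rho a)}\big)$, and
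$$\mu(\widetilde f_\ell)=q^{-N^2/(4c)}\sum_{i\bmod a}\ \sum_{\varepsilon,\varepsilon'=\pm1}\varepsilon\varepsilon'\,\delta\Big(\frac1a\Big(i-\frac\varepsilon{2s}-\frac{\varepsilon'}{2\rho}\Big)\Big).\tag{4.4}$$
Under $\beta\mapsto-\beta$, the expression (4.3) is odd and (4.4) is even. Hence (4.2) holds separately for the labels with $k=1$ and for those with $k=0$.

In each of (4.3) and (4.4), the offsets from $i$ are distinct and have absolute value less than $\frac12$. For (4.4) this uses $|\rho|>s\ge2$. Thus no cancellation takes place within either formula. The distance from $0$ to the support of $\mu(\widetilde f_\ell)$ is therefore
$$\frac1{2N}\quad\text{if }k=1,\qquad\qquad \frac1{2a}\Big(\frac1s-\frac1{|\rho|}\Big)=\frac1{2N}-\frac N{2|c|}\quad\text{if }k=0.$$

For fixed $c$, both quantities are strictly decreasing in $N$, and distinct labels with the same $k$ have distinct $N$. Fix a value of $k$ which occurs. Among its labels, the one with the largest $N$ has a point in its support which no other has. This contradicts (4.2). $\square$

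By Proposition 4.1, we can choose $C$-linear maps $\lambda_\ell:E\to C$ which vanish on $\nabla E$ and satisfy $\lambda_\ell(f_\ell)=1$ and $\lambda_\ell(f_{\ell'})=0$ for $\ell'\ne\ell$. We abbreviate $D_\ell:=D_{\lambda_\ell}$.

## 5. Colored Jones polynomials as nested sums and proof of Theorems 1.1 and 1.2

### 5.1. Removing a root

Let $\tau=(r,s,\Phi)$ be a tree, where $\Phi$ consists of $k$ trees. For $a\ge1$, define the label
$$\ell(\tau,a):=\big(a,\ s,\ r-s\kappa(\Phi),\ k\big).$$

**Proposition 5.1.** *Let $d=|\tau|$, $a\ge1$, and $b\in\mathbb Z$. Then $A_\tau(an+b)\in P_d$, and its class $v_{\tau,a}\in V_d$ does not depend on $b$. For a forest $\Psi$, put $v_{\Psi,a}:=\prod_{\tau'\in\Psi}v_{\tau',a}$. Then*
$$D_\ell\, v_{\tau,a}=\begin{cases}v_{\Phi,sa}&\text{if }\ell=\ell(\tau,a),\\ 0&\text{otherwise.}\end{cases}$$

*Proof.* We use induction on $d$. By the induction hypothesis and Lemma 3.1, each function $B_\Phi(san+b)$ lies in $P_{d-1}$ and has class $v_{\Phi,sa}$. This also holds for $d=1$, when $B_\Phi=1$.

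Replace $n$ by $an+b$ in (2.5). Since $\varphi^\pm(an+b)\in E$, we obtain
$$A_\tau(an+b)-A_\tau(an+b-1)\equiv(\varphi^+-\varphi^-)(an+b)\,B_\Phi(san)\pmod{R_{d-2}}.\tag{5.1}$$
In particular the left-hand side lies in $R_{d-1}$.

The function $\nabla\big(A_\tau(an+b)\big)$ is a sum of $a$ such differences, so $A_\tau(an+b)\in P_d$. The same observation shows that its class is independent of $b$. Finally, summing (5.1) over $b=0,-1,\dots,1-a$ gives
$$\nabla\big(A_\tau(an)\big)\equiv f_{\ell(\tau,a)}(n)\,B_\Phi(san)\pmod{R_{d-2}}.$$
Lemma 3.2 now yields the formula for $D_\ell$. $\square$

### 5.2. Recovering a forest from a word

Let $p$ be a vertex of a forest $\Phi$. Let $\tau_p$ be the tree formed by $p$ and its descendants. Let $a_p$ be the product of the numbers $s$ carried by the strict ancestors of $p$, so that $a_p=1$ for a root. We give $p$ the label $\ell(\tau_p,a_p)$.

Order the labels lexicographically. Because $s\ge2$, *every vertex has a strictly smaller label than each of its children*.

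A *listing* of $\Phi$ is an ordering of its vertices in which parents precede their children. Its *word* is the corresponding sequence of labels. Let $w(\Phi)$ be the lexicographically largest word of a listing.

**Lemma 5.2.** *The word $w(\Phi)$ determines $\Phi$.*

*Proof.* Take a listing with word $w(\Phi)$. At any stage, call an unlisted vertex *available* if it is a root or if its parent has been listed. The next vertex always has the largest label among the available ones. Otherwise we could choose a vertex with a larger label and complete the listing to obtain a larger word.

Let $p$ be a vertex with parent $p'$. Every vertex listed strictly between $p'$ and $p$ was chosen while $p$ was available, so its label is at least that of $p$. The label of $p'$ is smaller than that of $p$. Hence $p'$ is the last vertex before $p$ with a smaller label. If $p$ is a root, the same argument shows that no earlier vertex has a smaller label.

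Thus the word determines the underlying rooted forest together with its labels. The labels contain the numbers $s$. The numbers $r$ are recovered, starting from the leaves, from $r=\rho+s\sum_jr_js_j$, where the sum runs over the children. $\square$

**Example.** The two knots in (1.1) have the words
$$(1,2,15,0)\,(1,2,1,1)\,(2,2,3,0)\qquad\text{and}\qquad(1,2,13,0)\,(1,2,3,1)\,(2,2,3,0).$$

### 5.3. Proof of Theorems 1.1 and 1.2

Both theorems follow from a more precise statement.

**Theorem 5.3.** *The functions $J_\Phi$, where $\Phi$ runs through all forests, are linearly independent over $E$. The depth of $J_\Phi$ is exactly $|\Phi|$.*

*Proof.* By Proposition 5.1 and the Leibniz rule, applying $D_\ell$ to $v_{\Phi,1}$ gives a sum over the roots $p$ with label $\ell$. In the term belonging to $p$, the factor $v_{\tau_p,a_p}$ is replaced by the product of the corresponding factors for the children of $p$. Iterating, we find for $d=|\Phi|$ that
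$$D_{\ell_d}\cdots D_{\ell_1}v_{\Phi,1}=\#\{\text{listings of }\Phi\text{ with word }\ell_1\cdots\ell_d\}.\tag{5.2}$$

We claim that the classes $v_{\Phi,1}$ with $|\Phi|=d$ are linearly independent over $C$. Given a nontrivial linear combination, choose the forest $\Phi_0$ occurring in it for which $w(\Phi_0)=\ell_1\cdots\ell_d$ is largest. By Lemma 5.2, all listings of the other forests have strictly smaller words. By (5.2), the operator $D_{\ell_d}\cdots D_{\ell_1}$ annihilates their classes and sends $v_{\Phi_0,1}$ to a positive integer. This proves the claim.

By Lemma 3.1 (3), these classes are linearly independent over $E$ in $R_d/R_{d-1}$. By (2.3), $J_\Phi$ is a multiple of $B_\Phi$ by an element of $E^\times$, and $B_\Phi$ has class $v_{\Phi,1}$. Hence the functions $J_\Phi$ with $|\Phi|=d$ lie in $R_d$ and are linearly independent over $E$ modulo $R_{d-1}$. In particular they have depth $d$.

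Finally, suppose that there is a nontrivial $E$-linear relation among the $J_\Phi$. Let $d$ be the largest size of a forest occurring in it. Reducing modulo $R_{d-1}$ gives a contradiction. $\square$

*Proof of Theorem 1.2.* Choose a forest for each $K_j$. These forests are distinct. A relation which holds for infinitely many $n$ holds in $\mathbb Q[n][[h]]$, so Theorem 5.3 gives $Q_j(q,X)=0$ for every $j$. Since $q$ is transcendental over $\mathbb Q$ and $X$ is transcendental over $C$, we get $Q_j=0$.

Theorem 5.3 also shows that distinct forests give distinct knots. In particular the knot of a tree is nontrivial, so every prime graph knot comes from a single tree. By (2.1), distinct monomials in the functions $J_\tau/u$ are the functions $J_\Phi/u$ of distinct forests. These are linearly independent, which proves the algebraic independence. $\square$

*Proof of Theorem 1.1.* If $K\ne K'$, then Theorem 1.2 excludes the relation $J_K-J_{K'}=0$. Hence $J_K(n)\ne J_{K'}(n)$ for all but finitely many $n$. For such an $n$, some coefficient in the expansion in $h$ differs, and this coefficient is a rational Vassiliev invariant. $\square$

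## 6. The Melvin–Morton–Rozansky expansion and proof of Theorem 1.3

### 6.1. Cabling as a differential operator

Put $y=n+\frac12$ and $x=hy$. By (1.2),
$$Z_K(x,h):=\big(q^{\frac12}-q^{-\frac12}\big)J_K(n)=2\sinh(x)\,\Lambda_K(x,h)$$
lies in $\mathbb Q[[x,h]]$. It is odd in $x$, and it is a unit of $\mathbb Q((x))[[h]]$.

**Lemma 6.1.** *There are $b_j\in\mathbb Q[[x,h]]$, depending only on $(r,s)$, with $b_0$ a unit, such that for $K=L_{r,s}$ we have*
$$Z_K(x,h)=\sum_{j\ge0}b_j\,h^j\,\partial_x^j\big(Z_L(sx,h)\big).$$

*Proof.* Consider the following odd elements of $\mathbb Q[y][[h]]$:
$$\alpha(y):=q^{rs(y^2-\frac14)}Z_K(hy,h),\qquad \omega(y):=q^{rsy^2-\frac r{4s}}Z_L(shy,h).$$
As in (2.4), the cabling formula gives
$$\alpha\big(y+\tfrac12\big)-\alpha\big(y-\tfrac12\big)=\omega\big(y+\tfrac1{2s}\big)-\omega\big(y-\tfrac1{2s}\big).$$

Let $\psi(z):=\sinh(\frac z{2s})/\sinh(\frac z2)$, an even power series with $\psi(0)=1/s$. By Taylor's formula, $\alpha-\psi(\partial_y)\omega$ has period one and is therefore independent of $y$. Since it is odd, it vanishes.

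We have $q^{-rsy^2}\partial_y\,q^{rsy^2}=2rsx+h\partial_x$, and so
$$Z_K(x,h)=q^{\frac14(rs-\frac rs)}\,\psi(2rsx+h\partial_x)\big(Z_L(sx,h)\big).$$
Give $x$ and $h\partial_x$ weight one and $h$ weight two. The commutation relation $[h\partial_x,x]=h$ is homogeneous, so we may move all derivatives to the right, one weight at a time. This gives the stated form, with $b_0(0,0)=1/s$. $\square$

### 6.2. Proof of Theorem 1.3

Let $M:=2m+2$. For $\varepsilon\in\{0,1\}^M$, let $K_{\varepsilon,0}$ be the unknot and let $K_{\varepsilon,i}$ be the $(3+2\varepsilon_i,2)$-cable of $K_{\varepsilon,i-1}$. Set
$$U_i(\varepsilon):=\frac{\partial_xZ_{K_{\varepsilon,i}}}{Z_{K_{\varepsilon,i}}}\in\mathbb Q((x))[[h]].$$

For $e\in\mathbb Z$, let $\mathcal G_e$ be the space of functions $\{0,1\}^M\to\mathbb Q((x))[[h]]$ whose coefficient of $h^j$ is, for every $j$, a polynomial in $\varepsilon$ of degree at most $2j+e$. A polynomial of negative degree is understood to be zero. These spaces increase with $e$ and are closed under $h$-adic limits, under $\partial_x$, and under $x\mapsto2x$. Moreover $\mathcal G_e\mathcal G_{e'}\subset\mathcal G_{e+e'}$ and $h\in\mathcal G_{-2}$. A function which depends on only one coordinate $\varepsilon_i$ lies in $\mathcal G_1$.

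We show by induction that $U_i\in\mathcal G_1$. This is clear for $i=0$. For the inductive step, put
$$\widetilde Z:=Z_{K_{\varepsilon,i-1}}(2x,h),\qquad \widetilde U:=\partial_x\widetilde Z/\widetilde Z\in\mathcal G_1.$$
Then $\partial_x^j\widetilde Z/\widetilde Z=(\partial_x+\widetilde U)^j1\in\mathcal G_j$. By Lemma 6.1,
$$Z_{K_{\varepsilon,i}}=b_0\widetilde Z\,(1+Y),\qquad Y:=\sum_{j\ge1}\frac{b_j}{b_0}\,h^j\,\frac{\partial_x^j\widetilde Z}{\widetilde Z},$$
where the $b_j$ depend on $\varepsilon$ only through $\varepsilon_i$. The $j$-th summand lies in $\mathcal G_{1-j}$. Hence $Y\in\mathcal G_0$, and $Y$ is divisible by $h$. It follows that
$$U_i=\widetilde U+\frac{\partial_xb_0}{b_0}+\frac{\partial_xY}{1+Y}\in\mathcal G_1.$$

Let $K_+$ and $K_-$ be the connected sums of the knots $K_{\varepsilon,M}$ over those $\varepsilon$ for which $|\varepsilon|:=\sum_i\varepsilon_i$ is even and odd, respectively. The alternating sum over $\{0,1\}^M$ annihilates every polynomial of degree less than $M$. Since $2m+1<M$, we obtain from (2.1) that
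$$\partial_x\log\frac{\Lambda_{K_+}}{\Lambda_{K_-}}=\sum_\varepsilon(-1)^{|\varepsilon|}U_M(\varepsilon)\equiv0\pmod{h^{m+1}}.$$
Thus $\log(\Lambda_{K_+}/\Lambda_{K_-})$ is congruent modulo $h^{m+1}$ to a series in $h$ alone. Every knot satisfies $\Lambda_K(h/2,h)=J_K(0)/u(0)=1$. Setting $x=h/2$ therefore gives
$$\Lambda_{K_+}\equiv\Lambda_{K_-}\pmod{h^{m+1}}.$$

By Lemma 6.1, the same congruence holds for the $(1,2)$-cables of $K_+$ and $K_-$. These two knots come from different trees, so they are distinct by Theorem 5.3. They are prime because cables of nontrivial knots are prime [23]. $\square$

## 7. Conclusion and further questions

1. Theorem 1.1 compares graph knots with one another. It does not show that $J_K$ detects a graph knot among all knots. The Kashaev invariants of graph knots do not grow exponentially [26], so any other knot with the same colored Jones polynomials as a graph knot would violate the volume conjecture [18].

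2. Do the colored Jones polynomials classify unoriented graph links? Here one meets sums in several variables which are not nested in an obvious way.

3. Does the Ohtsuki series classify the graph homology spheres of [9]? There is no color to shift in this setting. For Seifert homology spheres, the modular properties found by Lawrence and Zagier [14] offer a possible substitute.

4. For two graph knots of given crossing number, how large must $n$ be before $J_K(n)$ tells them apart? Our proof gives no explicit bound.

## References

[1] S. A. Abramov, *On the summation of rational functions*, USSR Comput. Math. Math. Phys. **11** (1971).

[2] K. Baker, K. Motegi, and T. Takata, *The strong slope conjecture for cablings and connected sums*, New York J. Math. **27** (2021).

[3] D. Bar-Natan and S. Garoufalidis, *On the Melvin–Morton–Rozansky conjecture*, Invent. Math. **125** (1996).

[4] D. Bar-Natan, *On the Vassiliev knot invariants*, Topology **34** (1995).

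[5] J. Birman and X.-S. Lin, *Knot polynomials and Vassiliev's invariants*, Invent. Math. **111** (1993).

[6] K. Bringmann, J. Kaszian, and A. Milas, *Higher depth quantum modular forms, multiple Eichler integrals, and $\mathfrak{sl}_3$ false theta functions*, Res. Math. Sci. **6** (2019).

[7] W. Burau, *Kennzeichnung der Schlauchknoten*, Abh. Math. Sem. Univ. Hamburg **9** (1933).

[8] K.-T. Chen, *Iterated path integrals*, Bull. Amer. Math. Soc. **83** (1977).

[9] D. Eisenbud and W. Neumann, *Three-dimensional link theory and invariants of plane curve singularities*, Ann. of Math. Stud. **110**, Princeton, 1985.

[10] C. McA. Gordon, *Dehn surgery and satellite knots*, Trans. Amer. Math. Soc. **275** (1983).

[11] M. Hedden, P. Kirk, and C. Livingston, *Non-slice linear combinations of algebraic knots*, J. Eur. Math. Soc. **14** (2012).

[12] E. Kalfagianni, *The strong slope conjecture and torus knots*, J. Math. Soc. Japan **72** (2020).

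[13] M. Karr, *Summation in finite terms*, J. ACM **28** (1981).

[14] R. Lawrence and D. Zagier, *Modular forms and quantum invariants of 3-manifolds*, Asian J. Math. **3** (1999).

[15] P. Melvin and H. Morton, *The coloured Jones function*, Comm. Math. Phys. **169** (1995).

[16] H. Morton, *The coloured Jones function and Alexander polynomial for torus knots*, Math. Proc. Cambridge Philos. Soc. **117** (1995).

[17] H. Morton and P. Traczyk, *The Jones polynomial of satellite links around mutants*, in: Braids, Contemp. Math. **78** (1988).

[18] H. Murakami and J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. **186** (2001).

[19] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, Geom. Topol. Monogr. **4** (2002).

[20] D. Radford, *A natural ring basis for the shuffle algebra and an application to group schemes*, J. Algebra **58** (1979).

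[21] L. Rozansky, *The universal R-matrix, Burau representation, and the Melvin–Morton expansion of the colored Jones polynomial*, Adv. Math. **134** (1998).

[22] C. Schneider, *Parameterized telescoping proves algebraic independence of sums*, Ann. Comb. **14** (2010).

[23] H. Schubert, *Knoten und Vollringe*, Acta Math. **90** (1953).

[24] T. Soma, *The Gromov invariant of links*, Invent. Math. **64** (1981).

[25] A. Stoimenow and T. Tanaka, *Mutation and the colored Jones polynomial*, J. Gökova Geom. Topol. **3** (2009).

[26] R. van der Veen, *A cabling formula for the colored Jones polynomial*, arXiv:0807.2679.
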